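\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pos}{\Phi^+}
\newcommand{\lp}{{}^{\perp}}
\DeclareMathOperator{\Bic}{Bic}
\DeclareMathOperator{\Camb}{Camb}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
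\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{eg}[theorem]{Example}

\title{Cambrian Quotients of Extended Weak Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a skew-symmetrizable integer matrix and let $W$ be the associated Weyl group.
When $W$ is finite, Reading's Cambrian lattice is the quotient of weak order by one relation for each edge of the Dynkin diagram, and its Hasse diagram is the exchange graph of the cluster algebra of $B$.
When $W$ is infinite, weak order sees only part of the exchange graph.
We impose Reading's relations on Dyer's extended weak order, the poset of all biclosed sets of positive roots.
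For every acyclic $B$, tame or wild, we prove that the whole exchange graph is a connected component of the Hasse diagram of the resulting profinite lattice, with the $c$-vectors as edge labels.
For arbitrary $B$ we determine this lattice explicitly.
For every skew-symmetric $B$, we show that it contracts exactly those mutations whose $c$-vectors are not real roots.
\end{abstract}

\maketitle

\section{Main result}

The subjects of this paper are biclosed sets, lattice congruences and cluster algebras.
This first section is written for a reader who has met all three.
Other readers may prefer to begin with the examples in Section~\ref{sec:examples} and the definitions in Section~\ref{sec:background}.

Let $B=(b_{ij})$ be a skew-symmetrizable $n\times n$ integer matrix.
Let $\Phi\subset V$ be the set of real roots for the Cartan matrix with off-diagonal entries $-|b_{ij}|$, with simple roots $\alpha_i$, positive roots $\pos$ and Weyl group $W$.
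A set $J\subseteq\pos$ is \newword{closed} if it contains every root in the positive span of two of its elements, and \newword{biclosed} if both $J$ and $\pos\setminus J$ are closed.
If $\theta\in V^*$ vanishes on no root, then $J_\theta=\{\beta\in\pos:\theta(\beta)<0\}$ is biclosed; such sets are \newword{separable}.
\newword{Extended weak order} is the set $\Bic$ of all biclosed sets, ordered by containment.
We will see in Theorem~\ref{thm:model} that it is a complete lattice.

Write $\pos_{ij}$ for the set of positive roots in the span of $\alpha_i$ and $\alpha_j$. \newword{Reading's relations} are
\begin{equation}\label{eq:R}\tag{R}
\{\alpha_j\}\ \equiv\ \pos_{ij}\setminus\{\alpha_i\}\qquad\text{whenever } b_{ij}>0 .
\end{equation}
Call a lattice homomorphism $f$ with domain $\Bic$ \newword{finitary} if $f(J)$ depends only on the intersection of $J$ with some fixed finite set of roots.
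The \newword{Cambrian congruence} identifies $J$ with $J'$ if $f(J)=f(J')$ for every finitary $f$ which respects~\eqref{eq:R}.
We write $\Camb(B)$ for the quotient.
In other words, $\Camb(B)$ is the largest profinite quotient of $\Bic$ in which~\eqref{eq:R} holds.
When $W$ is finite, this is Reading's original definition of the Cambrian lattice~\cite{Rea06}.
We will see that each cover $x\lessdot y$ in $\Camb(B)$ has a \newword{root label}: a unique root $\beta$ such that $J\in x$ and $J\cup\{\beta\}\in y$ for some $J$.

Each seed $t$ of the cluster algebra of $B$ has $n$ $c$-vectors, which we regard as vectors in $V$.
Let $\Cone(t)$ be the set of $\theta\in V^*$ which are positive on all of them; this is the interior of the $g$-vector cone of $t$.
We direct each edge of the exchange graph away from the seed at which its $c$-vector is positive.

\begin{theorem}\label{thm:main}
Let $B$ be acyclic. For each seed $t$ there is an element $x_t$ of $\Camb(B)$ such that
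\[ J_\theta\in x_t \quad\Longleftrightarrow\quad \theta\in\Cone(t). \]
The map $t\mapsto x_t$ is an isomorphism from the directed exchange graph onto the connected component of the minimum element in the Hasse diagram of $\Camb(B)$.
It takes the positive $c$-vector of each edge to the root label of the corresponding cover.
\end{theorem}

In finite type this is a theorem of Reading and Speyer~\cite{Rea06,RS09}.
For infinite $W$, the same authors built a Cambrian semilattice out of $W$ itself~\cite{RS11,RS16}, which accounts for those seeds whose cones meet the Tits cone.
By gluing two such semilattices they reached every seed in affine type~\cite{RS18}.
The problem of describing all acyclic cluster algebras by an equivalence relation on a lattice extending weak order is posed by Dana, Speyer and Thomas in the introduction to~\cite{DST}.
Cluster algebras are also among the motivations given by Barkley and Speyer for their classification of affine biclosed sets~\cite{BS22}.
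In type $\widetilde A$, Barkley and Defant~\cite{BD} constructed a quotient of $\Bic$ for the oriented cycle, and Abou-Yassin~\cite{AY} extended Coxeter-sortable elements.
Garver and McConville~\cite{GM} realized the exchange graphs of type $A$ and of oriented cycles as quotients of other, finite, lattices of biclosed sets.

We deduce Theorem~\ref{thm:main} from a description of $\Camb(B)$ which does not need acyclicity.
Let $\cE$ be the set of isomorphism classes of exceptional nilpotent representations of the valued quiver of $B$, and write $[M]$ for the dimension vector of $M$.
A \newword{maximal orthogonal pair} is a pair $(\cX,\cY)$ of subsets of $\cE$ with $\Hom(\cX,\cY)=0$, such that neither set can be enlarged while keeping this property.
We order such pairs by containment of $\cX$.

\begin{theorem}\label{thm:structure}
For every skew-symmetrizable $B$, the poset $\Camb(B)$ is a complete lattice, and the map $\Bic\to\Camb(B)$ preserves all meets and joins.
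This lattice is isomorphic to the poset of maximal orthogonal pairs.
The congruence class corresponding to $(\cX,\cY)$ is
\[ \{J\in\Bic:\ [X]\in J \text{ for all } X\in\cX,\ \ [Y]\notin J\text{ for all } Y\in\cY\}. \]
\end{theorem}

For quivers with oriented cycles, we can say exactly how much of the exchange graph survives.

\begin{theorem}\label{thm:cyclic}
Let $B$ be any skew-symmetric integer matrix.
For each seed $t$, the sets $J_\theta$ with $\theta\in\Cone(t)$ lie in a single class $x_t\in\Camb(B)$.
Let $t\to t'$ be an edge with positive $c$-vector $c$.
If $c\in\Phi$, then $x_t\lessdot x_{t'}$ with root label $c$; if $c\notin\Phi$, then $x_t=x_{t'}$.
The conclusion of Theorem~\ref{thm:main} holds for $B$ if and only if every $c$-vector of $B$ is a real root.
\end{theorem}

Our definitions presuppose that $\Bic$ is a lattice.
Dyer conjectured this for all Coxeter groups~\cite{Dyer}; see~\cite{BS23} for affine type and~\cite{BDHMMS} for rank three.
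We need it for every $\Phi$ as above, together with control of the cover relations, so we derive what we need from modules over the preprojective algebra.
The map we use, which sends a torsion class to the dimension vectors of its real bricks, was suggested in~\cite{DST}.
In Dynkin type the corresponding results are in~\cite{Miz,DIRRT}.
Given this model, the main point is to show that the finitely many rank two relations~\eqref{eq:R} force all of the identifications in Theorem~\ref{thm:structure}.

We do not treat noncrystallographic Coxeter groups, and we make no claim about the exchange graph when $B$ is neither acyclic nor skew-symmetric.

The paper proceeds as follows.
Section~\ref{sec:examples} works out two examples and Section~\ref{sec:background} fixes notation.
Section~\ref{sec:model} constructs the model of $\Bic$.
Section~\ref{sec:congruence} proves Theorem~\ref{thm:structure}.
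Section~\ref{sec:cluster} proves Theorems~\ref{thm:main} and~\ref{thm:cyclic}, and extends Reading's bijection with noncrossing partitions.

\section{Motivating examples: Two affine root systems}\label{sec:examples}

\begin{eg}
Let $n=2$ and $b_{12}=-b_{21}=2$, and put $\delta=\alpha_1+\alpha_2$. In angular order, the positive roots are
\[ \alpha_1,\ \alpha_1+\delta,\ \alpha_1+2\delta,\ \ldots\ \ldots,\ \alpha_2+2\delta,\ \alpha_2+\delta,\ \alpha_2 . \]
The biclosed sets are the initial and the final segments of this list.
The relation~\eqref{eq:R} merges all proper nonempty final segments into one class $y$, and nothing else is identified.
So $\Camb(B)$ is the chain of initial segments together with a second chain $\emptyset\lessdot y\lessdot\pos$.
The set $\{\alpha_1+k\delta:k\geq0\}$ is an isolated vertex of the Hasse diagram.
The other vertices form a two-way infinite path, which is the exchange graph.
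The cofinite initial segments give infinitely many seeds whose classes contain no inversion set.
\end{eg}

\begin{eg}
Take type $\widetilde A_3$, with indices $0,1,2,3$ and $b_{01}=b_{03}=b_{21}=b_{23}=1$.
Mutating at $0$ and then $1$ leads to the class of $\{\alpha_0,\alpha_0+\alpha_1\}$.
Mutating at $2$ and then $3$ leads to the class of $\{\alpha_2,\alpha_2+\alpha_3\}$.
The join of these two sets in $\Bic$ is computed in~\cite{BS22}. Let $x$ be its class.

Write $E_{ij}$ for the exceptional representation of dimension $\alpha_i+\alpha_j$.
There are no nonzero maps from $E_{01}$ or $E_{23}$ to $E_{03}$ or $E_{21}$, so in the pair $(\cX,\cY)$ attached to $x$ we have $E_{01},E_{23}\in\cX$ and $E_{03},E_{21}\in\cY$.
Since $[E_{01}]+[E_{23}]=[E_{03}]+[E_{21}]$, Theorem~\ref{thm:structure} shows that no set in $x$ is separable.
Thus the join of two seeds need not be a seed, and may be visible only through nonseparable biclosed sets.
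\end{eg}

\section{Background}\label{sec:background}

\subsection{Roots, biclosed sets and seeds}

Fix positive integers $d_i$ with $d_ib_{ij}=-d_jb_{ji}$.
The space $V$ has basis $\alpha_1,\ldots,\alpha_n$. It carries a $W$-invariant symmetric form and a skew-symmetric form, given for $i\neq j$ by
\[ (\alpha_i,\alpha_i)=2d_i,\qquad (\alpha_i,\alpha_j)=-d_i|b_{ij}|,\qquad \omega(\alpha_i,\alpha_j)=d_ib_{ij}. \]
We have $\Phi=W\{\alpha_1,\ldots,\alpha_n\}$, so every root is a primitive lattice vector.
The \newword{height} $\hgt(v)$ is the sum of the coordinates of $v$.
A \newword{plane} is a two-dimensional subspace spanned by roots.
The positive roots in a plane have two angular orders, and $J$ is biclosed exactly when it meets every plane in an initial segment of one of them.

Put $D(J)=J\cup-(\pos\setminus J)$. The rule $D(w\cdot J)=wD(J)$ defines an action of $W$ on $\Bic$; see~\cite[Section~4.1]{Dyer} or~\cite{BS22}.
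For a simple reflection it reads $s_i\cdot J=s_i(J\setminus\{\alpha_i\})\cup(\{\alpha_i\}\setminus J)$.

The $c$-vectors of the initial seed are $\alpha_1,\ldots,\alpha_n$.
Every $c$-vector $c_k$ has a sign $\epsilon_k=\pm1$ such that $\epsilon_kc_k$ has nonnegative coordinates, and mutation at $k$ is given by
\[ c_k'=-c_k,\qquad c_j'=c_j+\max\bigl(0,\ \epsilon_k\,\omega(c_k,c_j)/d_k\bigr)\,c_k\quad(j\neq k). \]
The vertices of the exchange graph, which we call seeds, correspond bijectively to the sets $\{c_1,\ldots,c_n\}$ obtained in this way.
For these facts see~\cite{NZ,GHKK,Nak}.

\subsection{Preprojective algebras}\label{sec:preprojective}

We use species as in~\cite{DST}.
Let $\kappa$ be a field of characteristic zero with a cyclic Galois extension of degree $\operatorname{lcm}(d_1,\ldots,d_n)$.
We may always take $\kappa=\QQ$, and we may take $\kappa=\CC$ if all $d_i=1$.
Let $\kappa_i$ be the intermediate field of degree $d_i$.
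When $b_{ij}>0$, draw $d_ib_{ij}/\operatorname{lcm}(d_i,d_j)$ arrows $a:i\to j$, and let $\kappa_a$ be the compositum $\kappa_i\kappa_j$.
We say $B$ is \newword{acyclic} if this quiver has no oriented cycle.
For each arrow $a$ add a \newword{starred} arrow $a^*:j\to i$, and put $\kappa_{a^*}=\kappa_a$, $a^{**}=a$, $\epsilon(a)=1$ and $\epsilon(a^*)=-1$.

Let $\lambda\in\kappa^n$.
A \newword{$\Pi^\lambda$-module} $M$ consists of a finite-dimensional $\kappa_i$-space $M_i$ for each $i$ and a $\kappa_a$-linear map $M_a:\kappa_a\otimes_{\kappa_i}M_i\to\kappa_a\otimes_{\kappa_j}M_j$ for each arrow $a:i\to j$, starred or not, such that for all $i$
\[ \mu_i(M):=\sum_{a\text{ ending at }i}\epsilon(a)\Tr_{\kappa_a/\kappa_i}(M_aM_{a^*})=\lambda_i\,\mathrm{Id}. \]
The field trace is applied to each matrix entry.
A morphism is a family of $\kappa_i$-linear maps commuting with the arrows.
These are the modules over the deformed preprojective algebra of~\cite{CBH}, in its species form.
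We put $[M]=\sum(\dim_{\kappa_i}M_i)\alpha_i$.

Except in the proof of Lemma~\ref{lem:full}, we need only $\lambda=0$.
In that case let $S_i$ be the module with $[S_i]=\alpha_i$, and let $\cA$ be the category of modules all of whose composition factors are among the $S_i$.
Replacing each $M_a$ by the transpose of $M_{a^*}$ is a duality preserving dimension vectors, so statements about modules may be dualized.

For $\Pi^\lambda$-modules $M$ and $N$, let $C(M,N)$ be the complex
\[ \bigoplus_i\Hom_{\kappa_i}(M_i,N_i)\xrightarrow{d^0}\bigoplus_{a:i\to j}\Hom_{\kappa_a}(\kappa_a\otimes M_i,\kappa_a\otimes N_j)\xrightarrow{d^1}\bigoplus_i\Hom_{\kappa_i}(M_i,N_i), \]
\[ (d^0f)_a=N_af-fM_a,\qquad (d^1g)_i=\sum_{a\text{ ending at }i}\epsilon(a)\Tr_{\kappa_a/\kappa_i}(N_ag_{a^*}+g_aM_{a^*}). \]
It is exact in each argument, and $H^0=\Hom(M,N)$ and $H^1=\Ext^1(M,N)$.
Pair $C^2(M,N)$ with $C^0(N,M)$ by $\langle e,u\rangle=\sum_i\tr_\kappa(e_iu_i)$.
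Cyclicity of the trace gives $\langle d^1g,u\rangle=\sum_a\epsilon(a)\tr_\kappa\bigl(g_a(M_{a^*}u-uN_{a^*})\bigr)$, so $H^2\cong\Hom(N,M)^*$.
Taking Euler characteristics gives Crawley-Boevey's formula~\cite{CB}
\begin{equation}\label{eq:CB}
\hom(M,N)-\ext^1(M,N)+\hom(N,M)=([M],[N]),
\end{equation}
where lower case denotes dimension over $\kappa$.

A module is \newword{rigid} if $\Ext^1(M,M)=0$, a \newword{brick} if $\End(M)$ is a division ring, and a \newword{real brick} if it is both.
Two modules are \newword{orthogonal} if there are no nonzero maps between them in either direction.
For a class $\cX$ of modules, put $\cX^\perp=\{N:\Hom(\cX,N)=0\}$ and $\lp\cX=\{N:\Hom(N,\cX)=0\}$.

Finally, we recall the reflection functor $\Sigma_i$ on $\cA$, which replaces $M_i$ by the kernel of the total map into $M_i$.

\begin{proposition}[\cite{BK}; see \cite{DST} for species]\label{prop:reflection}
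The functor $\Sigma_i$ restricts to an equivalence $\lp S_i\to S_i^\perp$. This equivalence preserves short exact sequences and satisfies $[\Sigma_iM]=s_i[M]$.
There is a natural map $M\to\Sigma_iM$ whose kernel is the largest submodule of $M$ in $\add S_i$ and whose cokernel lies in $\add S_i$.
\end{proposition}

\subsection{Torsion classes}

A \newword{torsion class} in an abelian length category is a class $T$ containing $0$ and closed under quotients and extensions.
Each object $M$ has a \newword{torsion part} $t_TM\in T$ with $M/t_TM\in T^\perp$.
The classes $T^\perp$ are the \newword{torsion-free classes}.
Torsion classes form a complete lattice, in which meets are intersections and $(\bigvee T_r)^\perp=\bigcap T_r^\perp$.

We write $\Filt(\cX)$ for the objects having a filtration with factors in $\cX$.
The smallest torsion class $T(\cX)$ containing $\cX$ consists of the objects filtered by quotients of members of $\cX$.
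If $\cX$ is a set of pairwise orthogonal bricks, then $\Filt(\cX)$ is \newword{wide}, meaning closed under kernels, cokernels and extensions, and its simple objects are the members of $\cX$~\cite{Rin76}.
The following is a small variant of a lemma of Asai~\cite{Asai}.

\begin{lemma}\label{lem:peel}
Let $T$ be a torsion class, let $\cX\subseteq T^\perp$ be a set of pairwise orthogonal bricks, let $U=T\vee T(\cX)$, and let $\cX'\subseteq\cX$.
Then every $N\in U$ has a subobject $N'\in U\cap\lp\cX'$ with $N/N'\in\Filt(\cX')$.
In particular, $U\cap(U\cap\lp\cX')^\perp=\Filt(\cX')$.
\end{lemma}

\begin{proof}
By induction on length, it suffices to show that a nonzero map $f:N\to X$ with $X\in\cX$ is onto and has kernel in $U$.
Filter $N$ by objects of $T$ and quotients of members of $\cX$, and let $N_r$ be the first step on which $f$ is nonzero.
The factor $N_r/N_{r-1}$ has a nonzero map to $X$. It must therefore be a quotient of $X$, and the map must be an isomorphism.
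Hence $f$ is onto and $\ker f/N_{r-1}\cong N/N_r$, so $\ker f\in U$.
\end{proof}

\section{A module-theoretic model for biclosed sets}\label{sec:model}

\subsection{Rigid modules}

The first three lemmas of this section hold in any wide subcategory of the category of $\Pi^\lambda$-modules.
Part~(a) of the first is Mukai's lemma~\cite{Muk} in our setting.

\begin{lemma}\label{lem:mukai}
\begin{enumerate}
\item[(a)] If $M$ is rigid and $A\subseteq M$ satisfies $\Hom(A,M/A)=0$, then $A$ and $M/A$ are rigid.
\item[(b)] A brick $Z$ is real if and only if $([Z],[Z])>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $Q=M/A$, and let $C_+$ be the kernel of the surjection $C(M,M)\to C(A,Q)$.
Since $H^0C(A,Q)=0$ and $H^1C(M,M)=0$, we have $H^1C_+=0$.
There is an exact sequence $0\to C(Q,A)\to C_+\to C(A,A)\oplus C(Q,Q)\to0$, and $H^2C(Q,A)\cong\Hom(A,Q)^*=0$. So $H^1C(A,A)=H^1C(Q,Q)=0$.

(b) The number $\tfrac12([Z],[Z])$ is the dimension of $C^0(Z,Z)$ minus that of the unstarred half of $C^1(Z,Z)$.
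Both are vector spaces over $\End(Z)$, so $([Z],[Z])$ is a multiple of $2\hom(Z,Z)$.
By~\eqref{eq:CB}, it is positive exactly when $\ext^1(Z,Z)=0$.
\end{proof}

\begin{lemma}\label{lem:realsub}
A nonzero rigid object of a torsion class $T$ has a subobject which is a real brick in $T$.
Dually, a nonzero rigid object of a torsion-free class has a quotient which is a real brick in that class.
\end{lemma}

\begin{proof}
Let $M$ be a minimal nonzero rigid subobject lying in $T$.
Let $Z$ be an image of a nonzero endomorphism of $M$, of least possible length. Then $Z$ is a brick and $T(Z)\subseteq T$.
The $T(Z)$-torsion part of $M$ is nonzero, and is rigid by Lemma~\ref{lem:mukai}(a), so $M\in T(Z)$.
Lemma~\ref{lem:peel} gives a subobject $M'\in T(Z)\cap\lp Z$ with $M/M'\in\Filt(Z)$.
This subobject is rigid, and it is proper because $M$ maps onto $Z$. So $M'=0$.
Thus $[M]$ is a multiple of $[Z]$. Since $([M],[M])>0$, the brick $Z$ is real.
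\end{proof}

\subsection{Rank two}

Let $X$ and $Y$ be orthogonal real bricks, and put $\alpha=[X]$ and $\gamma=[Y]$.
By~\eqref{eq:CB} we have $\ext^1(X,Y)=\ext^1(Y,X)=-(\alpha,\gamma)$.
This number is divisible by $\hom(X,X)=\tfrac12(\alpha,\alpha)$ and by $\hom(Y,Y)=\tfrac12(\gamma,\gamma)$.
So $\alpha$ and $\gamma$ are the simple roots of a crystallographic root system of rank two. We denote its positive real roots by $R^+(X,Y)$.
Define the \newword{slope} of $p\alpha+q\gamma$ to be $q/(p+q)$.

By orthogonality, the modules $M$ admitting a sequence $0\to X^p\to M\to Y^q\to0$ form a full subcategory equivalent to the category of representations of the bimodule $\Ext^1(Y,X)$.
This is the module category of a hereditary algebra with two simple modules.
Its preprojective and preinjective indecomposables are bricks $K_\rho$, one of each dimension $\rho\in R^+(X,Y)$.
Moreover $\Hom(K_\rho,K_{\rho'})\neq0$ whenever $\rho$ has smaller slope than $\rho'$, unless $(\rho,\rho')=(\alpha,\gamma)$; see~\cite{DR,Rin76}.
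The $K_\rho$ are real by Lemma~\ref{lem:mukai}(b).
Exchanging $X$ and $Y$ gives a second family $K'_\rho$.

\begin{lemma}\label{lem:ranktwo}
Every real brick in $\Filt(X,Y)$ is some $K_\rho$ or $K'_\rho$.
The only orthogonal pair among these bricks is $\{X,Y\}$.
\end{lemma}

\begin{proof}
We work in $\Filt(X,Y)$. Let $M\neq X,Y$ be a real brick, of dimension $\rho=p\alpha+q\gamma$; in particular $(\alpha,\gamma)\neq 0$.
Let $G$ be the associated graded object of its socle filtration.
The division ring $\End(M)$ acts on $\Hom(X,G)$ and on $\Hom(Y,G)$, so $(\rho,\rho)$ divides $p(\alpha,\alpha)$ and $q(\gamma,\gamma)$.
In rank two, a lattice vector of positive norm with this property is a real root~\cite[Proposition~5.10]{Kac}. So $\rho\in R^+(X,Y)$.

No simple object is both a subobject and a quotient of the brick $M$.
By symmetry we may therefore assume that
\begin{equation}\label{eq:type}
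\Hom(Y,M)=\Hom(M,X)=0 .
\end{equation}
We prove by induction on length that~\eqref{eq:type} implies $M\cong K_\rho$.

Suppose that $M$ has a subobject of larger slope, and hence a quotient of smaller slope.
The objects whose nonzero quotients all have slope larger than that of $M$ form a torsion class, and $M$ has a nonzero torsion part for it.
By Lemmas~\ref{lem:mukai}(a) and~\ref{lem:realsub}, $M$ has a real brick subobject $N$ of larger slope.
Dually, it has a real brick quotient $N'$ of smaller slope.
We have $\Hom(Y,N)=0$ and $N\neq X$, so $N$ is not simple and satisfies~\eqref{eq:type}. The same holds for $N'$.
By induction both belong to the family $K$, so $\Hom(N',N)\neq0$.
Then $M\twoheadrightarrow N'\to N\hookrightarrow M$ is a nonzero noninvertible endomorphism, which is impossible.

Thus $M$ has no subobject of larger slope, and by the same argument neither does $K_\rho$.
By~\eqref{eq:CB} there is a nonzero map between these two modules in some direction.
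Its image has the same slope as $\rho$. Since $\rho$ is primitive, the map is an isomorphism.

For the last statement, a nonsimple brick in either family is not orthogonal to $X$, to $Y$, or to another member of its family.
Nonsimple bricks from different families are related by a nonzero map $K_\rho\twoheadrightarrow Y\hookrightarrow K'_{\rho'}$.
\end{proof}

From now on, modules lie in $\cA$ unless we say otherwise.
A real brick other than $S_i$ lies in $\lp S_i$ or in $S_i^\perp$, so $\Sigma_i$ or its inverse takes it to a real brick of the reflected dimension.
Induction on height now gives the following fact from~\cite{DST}: \emph{the dimension vectors of the real bricks are exactly the positive roots.}

\begin{lemma}\label{lem:full}
Let $X$ and $Y$ be orthogonal real bricks, and let $P$ be the plane spanned by $[X]$ and $[Y]$. Then $R^+(X,Y)=\pos\cap P$.
\end{lemma}

\begin{proof}
The inclusion $\subseteq$ is clear. For the other, we deform.
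Choose $\lambda_i\in\hbar\,\kappa[[\hbar]]$ so that $\lambda(v):=\sum\lambda_id_iv_i$ vanishes on a lattice vector $v$ if and only if $v\in P$.
We consider $\Pi^\lambda$-modules over the base field $\kappa((\hbar))$.

We first lift any real brick $M$ with $[M]\in P$. Put $\Delta=\End(M)$.
Suppose that $\widetilde M_a$ are matrices over $\kappa_a[[\hbar]]$ which reduce to $M_a$, commute with $\Delta$, and satisfy $\mu(\widetilde M)-\lambda\equiv\hbar^me\pmod{\hbar^{m+1}}$, where $m\geq1$ and $e\in C^2(M,M)$.
For $m=1$ we may take $\widetilde M_a=M_a$.
Let $u\in\Delta$. Cyclicity of the trace gives $\langle\mu(\widetilde M),u\rangle=0$.
Each $M_i$ is a vector space over $\Delta$, so $\langle\lambda,u\rangle$ is a multiple of $\lambda([M])=0$.
Hence $\langle e,u\rangle=0$ for all $u\in\Delta$, which means that $e=d^1g$ for some $g$.
Now $e$ commutes with $\Delta$, the map $d^1$ is a map of $\Delta$-bimodules, and $\Delta\otimes_\kappa\Delta^{\mathrm{op}}$ is semisimple. So we may choose $g$ to commute with $\Delta$.
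Replacing $\widetilde M_a$ by $\widetilde M_a-\hbar^mg_a$ increases $m$, and in the limit we obtain a $\Pi^\lambda$-module $\widetilde M$.
By semicontinuity, lifting cannot increase the dimension of a Hom space.
Thus $\End(\widetilde M)=\Delta((\hbar))$, so $\widetilde M$ is a real brick. Likewise $\widetilde X$ and $\widetilde Y$ are orthogonal.

Next, every composition factor of a rigid $\Pi^\lambda$-module $N$ is a real brick.
Indeed, let $L\subseteq N$ be simple. The $\Filt(L)$-torsion part of $N$ is nonzero and rigid, with dimension a multiple of $[L]$, so $L$ is real. The quotient by this torsion part is rigid, and we induct.

Taking traces in the defining relation shows that every $\Pi^\lambda$-module has its dimension vector in $P$.
Of any three such vectors, one is a nonnegative combination of the other two.
Nonisomorphic simple modules pair nonpositively by~\eqref{eq:CB}, while real bricks have positive norm.
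So there are at most two simple real bricks.
Since $[X]$ and $[Y]$ are independent there are exactly two, say $L_1$ and $L_2$, and every real brick lies in $\Filt(L_1,L_2)$.
By Lemma~\ref{lem:ranktwo}, $\{\widetilde X,\widetilde Y\}=\{L_1,L_2\}$.
Finally, each $\beta\in\pos\cap P$ is the dimension of a real brick $M$, and Lemma~\ref{lem:ranktwo} applied to $\widetilde M$ gives $\beta\in R^+(X,Y)$.
\end{proof}

\subsection{Shadows and polygons}

An \newword{ideal} is a class $\cI\subseteq\cA$ closed under submodules and quotients.
Let $\cS=\cS(\cI)$ be the set of isomorphism classes of real bricks in $\cI$.
Following~\cite{DST}, we call $T\cap\cS$ the \newword{shadow} of the torsion class $T$ of $\cA$.
Let $L(\cI)$ be the set of shadows, ordered by containment.

\begin{lemma}\label{lem:shadow}
For torsion classes $T$ and $U$, the three conditions
\[ T\cap\cS\subseteq U,\qquad T\cap U^\perp\cap\cS=\emptyset,\qquad U^\perp\cap\cS\subseteq T^\perp \]
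are equivalent.
\end{lemma}

\begin{proof}
The first condition clearly implies the second.
Conversely, if $M\in T\cap\cS$ is not in $U$, then $M/t_UM$ is nonzero and rigid.
By Lemma~\ref{lem:realsub} it has a real brick quotient in $U^\perp$, and this brick lies in $T\cap U^\perp\cap\cS$.
The equivalence of the second and third conditions is dual.
\end{proof}

So, if $x$ is the shadow of $T$, then $x^\perp:=T^\perp\cap\cS$ depends only on $x$, and $x\mapsto x^\perp$ is an order anti-isomorphism onto its image.
Meets are intersections of torsion classes and joins are intersections of torsion-free classes.
It follows that $L(\cI)$ is a complete lattice and that taking shadows preserves all meets and joins.
The same is then true of the restriction $L(\cI)\to L(\cI')$ for $\cI'\subseteq\cI$.
Both $T(x)$ and $\lp(x^\perp)$ have shadow $x$. Hence the pairs $(x,x^\perp)$ are exactly the maximal orthogonal pairs in $\cS$.

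For $x\leq y$, we call $y\cap x^\perp$ the \newword{gap} of $[x,y]$; it is empty only if $x=y$.
For $M\in\cS$, let $j(M)$ and $m(M)$ be the shadows of $T(M)$ and $\lp M$.
The next lemma transfers the brick labeling of~\cite{BCZ,DIRRT} to shadows.

\begin{lemma}\label{lem:covers}
\begin{enumerate}
\item[(a)] A relation $x\leq y$ is a cover if and only if its gap is a single brick, which we call its \newword{label}.
\item[(b)] Every brick in the gap of $[x,y]$ labels some cover in $[x,y]$.
\item[(c)] If $M$ labels $x\lessdot y$ and $z\geq x$, then $M\in z$ or $M\in z^\perp$.
\item[(d)] A lattice homomorphism which identifies the ends of one cover with label $M$ does so for every cover with label $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ have shadow $x$.

(a) If $x<z<y$, then the gaps of $[x,z]$ and $[z,y]$ are disjoint nonempty subsets of the gap of $[x,y]$.
Conversely, let $M$ and $N$ lie in the gap of a cover.
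Then $T\vee T(M)$ has shadow $y$, so it contains $N$, and this forces $\Hom(M,N)\neq0$. By symmetry $\Hom(N,M)\neq0$.
By the proof of Lemma~\ref{lem:peel} these nonzero maps are onto, so $M\cong N$.

(b) Let $M$ be in the gap and put $U=T\vee T(M)$.
By Lemma~\ref{lem:peel}, the gap between the shadows of $U\cap\lp M$ and $U$ is $\Filt(M)\cap\cS=\{M\}$.

(c) If $M\notin z$, then the proof of Lemma~\ref{lem:shadow} gives a quotient of $M$ in $z^\perp$. It lies in the gap of $[x,y]$, so it equals $M$.

(d) For any cover $x\lessdot y$ with label $M$ we have $y=x\vee j(M)$ and $x=y\wedge m(M)$, so $x\wedge j(M)=j(M)\wedge m(M)$.
Hence $x$ and $y$ are identified if and only if $j(M)\wedge m(M)$ and $j(M)$ are.
\end{proof}

Let $\cI_h$ be the ideal of modules of height at most $h$, and put $\cS_h=\cS(\cI_h)$ and $L_h=L(\cI_h)$.
There are finitely many rigid modules of each dimension, because over $\overline\kappa$ they have open orbits in the module variety, and modules which become isomorphic over $\overline\kappa$ are isomorphic.
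So $L_h$ is finite.

\begin{lemma}\label{lem:polygon}
Two bricks $X,Y\in\cS_h$ label distinct upper covers of some $x\in L_h$ if and only if they are orthogonal.
In that case, let $z$ be the join of the two covers.
Then $[x,z]$ is the union of two maximal chains which meet only at $x$ and $z$.
From the bottom, their labels are
\[ Y,\ \ldots,K_\rho,\ldots,\ X\qquad\text{and}\qquad X,\ \ldots,K'_\rho,\ldots,\ Y . \]
The dimensions of these labels are the roots of $R^+(X,Y)$ of height at most $h$, in the two angular orders.
\end{lemma}

We call $[x,z]$ a \newword{polygon}, and its labels other than $X$ and $Y$ its \newword{side labels}.

\begin{proof}
Suppose that $X$ and $Y$ are orthogonal, and put $U=T(X,Y)$ and $T=U\cap\lp\{X,Y\}$.
Then $T^\perp$ is the smallest torsion-free class containing $U^\perp$, $X$ and $Y$.
The dual of Lemma~\ref{lem:peel} gives $(T\vee T(X))\cap T^\perp=\Filt(X)$, and likewise for $Y$.
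So $X$ and $Y$ label upper covers of the shadow of $T$.

Conversely, let $X$ and $Y$ label distinct upper covers $y_1$ and $y_2$ of $x$.
Then $Y\notin y_1$, so $Y\in y_1^\perp$ by Lemma~\ref{lem:covers}(c). Thus $\Hom(X,Y)=0$, and symmetrically $\Hom(Y,X)=0$.

For the same reason, the label of any third upper cover of $x$ lies in $y_1^\perp\cap y_2^\perp=z^\perp$.
So $y_1$ and $y_2$ are the only upper covers of $x$ in $[x,z]$, and $z\wedge m(X)\wedge m(Y)=x$.
Now let $T$ be the largest torsion class with shadow $x$, and put $U=T\vee T(X,Y)$.
Then $U\cap\lp\{X,Y\}=T$. By Lemma~\ref{lem:peel}, the gap of $[x,z]$ is $\Filt(X,Y)\cap\cS_h$, and $z\wedge m(X)\lessdot z$ is a cover with label $X$.

An element $w$ with $x<w<z$ contains exactly one of $X$ and $Y$.
If it contains $Y$, then $X\in w^\perp$ by Lemma~\ref{lem:covers}(c), so $w\in[y_2,\,z\wedge m(X)]$.
By Lemma~\ref{lem:ranktwo}, the gap of this interval consists of the $K_\rho\neq X,Y$ of height at most $h$.
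No two of these are orthogonal, so the interval is a chain. Each of them labels one of its covers.
There are no nonzero maps from a label to a later label, so they occur in order of decreasing slope.
The case $X\in w$ is symmetric.
\end{proof}

A \newword{polygon move} changes a maximal chain by replacing one side of a polygon with the other.
Any two maximal chains in an interval $[u,v]$ of $L_h$ are connected by polygon moves; compare~\cite{Rea16}.
Indeed, if they start with different covers $y_1$ and $y_2$, extend the two sides of $[u,y_1\vee y_2]$ by a common chain to $v$, and use downward induction on $u$.

\subsection{From shadows to biclosed sets}

\begin{proposition}\label{prop:chains}
Along any maximal chain of $L_h$, the dimensions of the labels list each positive root of height at most $h$ exactly once.
The roots in any one plane appear in angular order.
\end{proposition}

\begin{proof}
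Polygon moves preserve the multiset of dimensions.
Every root of height at most $h$ is the dimension of a real brick, hence of a label, so it occurs in every maximal chain.

Choose $\theta\in V^*$ so that $\sigma=\theta/\hgt$ takes different values on nonproportional dimension vectors of height at most $h$.
Let $T_{<s}$, respectively $T_{\leq s}$, be the torsion class of modules all of whose nonzero quotients have $\sigma<s$, respectively $\sigma\leq s$.
Refine the shadows of these classes, for $s\in\RR$, to a maximal chain.
Each label lies in some $T_{\leq s}\cap T_{<s}^\perp$. So its nonzero quotients have $\sigma\leq s$ and its nonzero submodules have $\sigma\geq s$.
Suppose that two labels have the same dimension $\beta$. By~\eqref{eq:CB} there is a nonzero map between them, and its image has dimension proportional to $\beta$.
Since $\beta$ is primitive the map is an isomorphism, whereas the labels along a chain are distinct.
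So in this chain each root occurs once. The roots are sorted by $\sigma$, which gives an angular order on each plane.

By Lemmas~\ref{lem:full} and~\ref{lem:polygon}, a polygon move reverses a consecutive block consisting of all positive roots of height at most $h$ in one plane.
Every other plane contains at most one root of this block. So the angular property passes to all maximal chains.
\end{proof}

For $x$ in $L(\cA)$ or in $L_h$, put $J(x)=\{[M]:M\in x\}$.

\begin{theorem}\label{thm:model}
The map $x\mapsto J(x)$ is an isomorphism of posets $L(\cA)\to\Bic$, and $\pos\setminus J(x)=\{[N]:N\in x^\perp\}$.
A cover with label $M$ adds the single root $[M]$.
Two elements have the same image in $L_h$ if and only if their biclosed sets agree in heights at most $h$.
\end{theorem}

\begin{proof}
\textbf{Step 1: The map is an order embedding.}
Let $x\in L_h$. All maximal chains of $[\hat0,x]$ give the same set of roots, and by Lemma~\ref{lem:covers}(b) this set is $J(x)$.
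In the same way, all maximal chains of $[x,\hat1]$ give the set $\{[N]:N\in x^\perp\}$.
By Proposition~\ref{prop:chains}, these two sets partition the positive roots of height at most $h$, and $J(x)$ meets each plane in an angular initial segment.
Letting $h$ grow, we see that $J(x)$ is biclosed for $x\in L(\cA)$, with the stated complement, and that covers behave as stated.
If $x\not\leq y$, in $L(\cA)$ or in $L_h$, then $x\cap y^\perp\neq\emptyset$ by Lemma~\ref{lem:shadow}, so $J(x)\not\subseteq J(y)$.
This proves everything except surjectivity.

\textbf{Step 2: Each biclosed set $J$ contains a largest set $J^-$ of the form $J(x)$.}
It suffices to show that the order ideal $G=\{x\in L_h:J(x)\subseteq J\}$ is closed under joins, for each $h$.
Since $J$ is closed, Lemma~\ref{lem:polygon} shows that if $G$ contains two upper covers of an element then it contains their join.
We now use the induction of~\cite{BEZ}, proving by downward induction on $w$ that $u\vee v\in G$ whenever $u,v\in G$ lie above $w$.
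We may assume that $u,v\neq w$. Choose $w\lessdot u_1\leq u$ and $w\lessdot v_1\leq v$.
Then $u_1\vee v_1\in G$. Induction at $u_1$ gives $u\vee v_1\in G$, and then induction at $v_1$ gives $u\vee v\in G$.

\textbf{Step 3: The image is stable under $W$.}
Let $x$ be the shadow of $T$, and suppose that $\alpha_i\notin J(x)$, so that $T\subseteq\lp S_i$.
Consider maximal chains of $L_h$ through the shadows of $T$ and $\lp S_i$. The only label above the latter is $S_i$.
So each positive root outside $J(x)\cup\{\alpha_i\}$ is the dimension of a real brick in $T^\perp\cap\lp S_i$.
Let $T'$ be the torsion class generated by $S_i$ and $\Sigma_iT$.
By Proposition~\ref{prop:reflection}, $\Sigma_i(T^\perp\cap\lp S_i)\subseteq T'^\perp$.
Hence the shadow $x'$ of $T'$ satisfies $J(x')=s_i\cdot J(x)$.
The case $\alpha_i\in J(x)$ is dual.

\textbf{Step 4: $J^-=J$.}
The set $\{\alpha_i\}$ comes from the torsion class $\add S_i$, so $J^-$ and $J$ always contain the same simple roots.
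The action of $s_i$ preserves containment between sets which agree at $\alpha_i$.
By Step~3 it follows that $s_i\cdot J^-\subseteq(s_i\cdot J)^-$, and applying this to $s_i\cdot J$ gives equality.
Therefore $w\cdot J^-=(w\cdot J)^-$ contains the same simple roots as $w\cdot J$, for every $w\in W$.
Every root is $W$-conjugate to a simple root, so $D(J^-)=D(J)$.
\end{proof}

\section{The Cambrian congruence}\label{sec:congruence}

From here on we identify $\Bic$ with $L(\cA)$.
Let $\cI_B$ be the ideal of modules on which all starred arrows vanish. These are the nilpotent representations of the valued quiver of $B$.
Such a representation $M$ is \newword{exceptional} if it is a brick without self-extensions in $\cI_B$.
These self-extensions form a vector space over $\End(M)$ of $\kappa$-dimension $\hom(M,M)-\tfrac12([M],[M])$.
So a brick in $\cI_B$ is exceptional exactly when it has positive norm, and $\cE=\cS(\cI_B)$.

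Our goal is to show that the Cambrian congruence is the kernel of $\Bic\to L(\cI_B)$.
The relations~\eqref{eq:R} only concern bricks supported on two vertices, so we need a way to pass from small bricks to large ones.

\subsection{Decompositions of a real brick}

A \newword{decomposition} of a real brick $M$ is a pair $\{X,Y\}$ of orthogonal real bricks with $M\in\Filt(X,Y)$ and $M\neq X,Y$.
Its \newword{plane} is the span of $[X]$ and $[Y]$.
One decomposition is not enough for our purposes, because an extension of two modules in $\cI_B$ may use starred arrows.
We show that two are enough, and that two exist.

\begin{lemma}\label{lem:twoplanes}
A real brick $M$ supported on at least three vertices has two decompositions with different planes.
\end{lemma}

\begin{proof}
We induct on height. Choose $i$ with $([M],\alpha_i)>0$.
By~\eqref{eq:CB} and duality, we may assume that $\Hom(M,S_i)\neq0$.
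Then $M\in S_i^\perp$, so $M=\Sigma_iM'$ for a real brick $M'\in\lp S_i$ of smaller height.
By Proposition~\ref{prop:reflection}, if $\{X,Y\}$ is a decomposition of $M'$ with plane $P$ and $X,Y\in\lp S_i$, then $\{\Sigma_iX,\Sigma_iY\}$ is a decomposition of $M$ with plane $s_iP$.

\textbf{Case 1:} $\Hom(S_i,M')\neq0$.
Then $M'$ has the same support as $M$, so by induction it has decompositions with two different planes.
It suffices to turn each decomposition $\{X,Y\}$ of $M'$, with plane $P$, into a decomposition of $M$ with plane $s_iP$.
We may assume that $S_i$ embeds in $X$.
If $X\neq S_i$, then $X\in\lp S_i$ because $X$ is a brick, and $Y\in\lp S_i$ because $\Hom(Y,X)=0$, so we apply $\Sigma_i$.
If $X=S_i$, then Lemma~\ref{lem:ranktwo} gives a sequence $0\to S_i^p\to M'\to Y^q\to0$.
The natural map $M'\to M$ then has image $Y^q$ and cokernel in $\add S_i$.
Also $M\neq Y$, since $\Hom(M,S_i)\neq 0$.
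So $\{S_i,Y\}$ is a decomposition of $M$, with plane $P=s_iP$.

\textbf{Case 2:} $\Hom(S_i,M')=0$.
Then the natural map $M'\to M$ is injective, and $\{S_i,M'\}$ is a decomposition of $M$ whose plane contains $\alpha_i$.
To find a second one, take $h$ large and consider the interval $[\hat0,m(S_i)]$ of $L_h$.
By Lemma~\ref{lem:covers}(b), some maximal chain of this interval has $M'$ as a label.
Let $S_k$ be a simple submodule of $M'$; then $k\neq i$.
A maximal chain through $j(S_k)$ does not have $M'$ as a label, since $M'$ lies in neither $\add S_k$ nor $S_k^\perp$.
The two chains are connected by polygon moves, so $M'$ is a side label of a polygon in this interval.
This gives a decomposition $\{X,Y\}$ of $M'$ with $X,Y\in\lp S_i$. Let $P$ be its plane.
If $\alpha_i$ were in $P$, then by Lemma~\ref{lem:full} it would be a nonnegative integer combination of $[X]$ and $[Y]$, forcing $X$ or $Y$ to be $S_i$.
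So $\alpha_i\notin P$, and the decomposition $\{\Sigma_iX,\Sigma_iY\}$ of $M$ has a plane which does not contain $\alpha_i$.
\end{proof}

The next proof uses the familiar fact that a rigid module over a graded algebra carries a lift of the Euler derivation; compare the appendix to~\cite{KMV}.

\begin{lemma}\label{lem:grading}
Suppose that a real brick $M$ has two decompositions with different planes, and that all the bricks in these decompositions lie in $\cI_B$. Then $M\in\cI_B$.
\end{lemma}

\begin{proof}
Define $g\in C^1(M,M)$ by $g_a=0$ and $g_{a^*}=M_{a^*}$ for each unstarred arrow $a$.
Then $d^1g=\mu(M)=0$. Since $M$ is rigid, $g=d^0\eta$ for some $\eta$. That is,
\[ \eta M_a=M_a\eta,\qquad(\eta+1)M_{a^*}=M_{a^*}\eta . \]
For a monic irreducible polynomial $\phi\in\kappa[z]$, let $M^\phi_i$ be the $\phi$-primary component of $\eta$ on $M_i$. This is a $\kappa_i$-subspace, so $M^\phi$ has a dimension vector $[M^\phi]$.

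Let $\{X,Y\}$ be one of the two decompositions.
By Lemma~\ref{lem:ranktwo}, we may name its members so that there is a sequence $0\to X^p\to M\to Y^q\to0$.
The composite $X^p\to M\xrightarrow{\eta}M\to Y^q$ commutes with the unstarred arrows, and the starred arrows vanish on its source and target.
So it is a map of modules, and hence is zero.
Thus $\eta$ induces maps on $X^p$ and $Y^q$, which are maps of modules for the same reason.
Their primary components are direct summands, and so are powers of $X$ and of $Y$.
It follows that $[M^\phi]$ lies in the plane of $\{X,Y\}$.

The two planes meet in the line through $[M]$, so each $[M^\phi]$ is a multiple of $[M]$.
Since $[M]$ is primitive, $M=M^\phi$ for a single $\phi$.
For large $r$ we then have $\phi(\eta+1)^rM_{a^*}=M_{a^*}\phi(\eta)^r=0$.
In characteristic zero the polynomials $\phi(z+1)$ and $\phi(z)$ are coprime, so $\phi(\eta+1)$ is invertible. Hence $M_{a^*}=0$.
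\end{proof}

\subsection{Reading's relations generate the congruence}

Let $b_{ij}>0$. The bricks $S_i$ and $S_j$ label upper covers of $\hat0$.
By Lemma~\ref{lem:polygon} and Theorem~\ref{thm:model}, the gap between $\{\alpha_j\}$ and $\pos_{ij}\setminus\{\alpha_i\}$ consists of the nonsimple real bricks $M$ with a sequence $0\to S_i^p\to M\to S_j^q\to0$.
On these, some arrow from $j$ to $i$ is nonzero, and such arrows are starred.
On the other real bricks of $\Filt(S_i,S_j)$, all arrows from $j$ to $i$ vanish. Therefore:
\begin{equation}\label{eq:gap}
\text{the gap of the relation~\eqref{eq:R} is the set of real bricks in $\Filt(S_i,S_j)$ which are not in $\cE$.}
\end{equation}

\begin{proposition}\label{prop:generate}
Every finitary homomorphism $f$ which respects~\eqref{eq:R} factors through $L(\cI_B)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:model}, $f$ factors through $L_h$ for some $h$, and we regard it as defined on $L_h$.
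Say that $M\in\cS_h$ is \newword{contracted} if $f$ identifies the ends of the covers labeled by $M$. This makes sense by Lemma~\ref{lem:covers}(d).

We first check that, if $M$ has a decomposition $\{X,Y\}$ with $X$ contracted, then $M$ is contracted.
By Lemmas~\ref{lem:ranktwo} and~\ref{lem:polygon}, $M$ is a side label of a polygon $[x,z]$ with bottom labels $X$ and $Y$.
We have $f(x)=f(x\vee j(X))$, and joining with $j(Y)$ gives $f(x\vee j(Y))=f(z)$.
We also have $f(z\wedge m(X))=f(z)$, and meeting with $m(Y)$ gives $f(x)=f(z\wedge m(Y))$.
So all side labels are contracted.

We now show by induction on height that every $M\in\cS_h\setminus\cE$ is contracted.
If $M$ is supported on at most two vertices, this follows from~\eqref{eq:gap}.
Otherwise, Lemmas~\ref{lem:twoplanes} and~\ref{lem:grading} provide a decomposition of $M$ with a member outside $\cE$.
That member has smaller height, so it is contracted, and hence so is $M$.

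Finally, suppose that $x,y\in L_h$ satisfy $x\cap\cE=y\cap\cE$.
Then the gaps of $[x\wedge y,x]$ and $[x\wedge y,y]$ are disjoint from $\cE$. So $f(x)=f(x\wedge y)=f(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The maps $\Bic\to L(\cI_B\cap\cI_h)$ are finitary, and they respect~\eqref{eq:R} by~\eqref{eq:gap}.
Together they distinguish any two biclosed sets with different images in $L(\cI_B)$.
With Proposition~\ref{prop:generate}, this shows that $\Camb(B)=L(\cI_B)$.
The statements about meets, joins and maximal orthogonal pairs now follow from the discussion after Lemma~\ref{lem:shadow}.

It remains to describe the classes.
Let $J$ be a biclosed set and let $(\cX',\cY')$ be the pair attached to it.
By Theorem~\ref{thm:model}, $J$ contains the dimensions of all members of $\cX'$ and of no members of $\cY'$.
Suppose that the same is true of another pair $(\cX,\cY)$.
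Then $\cX\cap\cY'$ and $\cX'\cap\cY$ are empty, so $\cX=\cX'$ by Lemma~\ref{lem:shadow}.
\end{proof}

\begin{remark}\label{rem:labels}
Let $x\lessdot y$ be a cover in $\Camb(B)$ with label $M$.
The construction in Lemma~\ref{lem:covers}(b) gives a cover of $\Bic$ with label $M$ which maps to $x\lessdot y$.
Conversely, any cover of $\Bic$ which maps to $x\lessdot y$ has $M$ in its gap, so has label $M$.
Thus the root label of $x\lessdot y$ is well defined, and equals $[M]$.
\end{remark}

\section{Cluster algebras}\label{sec:cluster}

\subsection{Seeds as torsion classes}

We treat two situations at once.
\begin{enumerate}
\item[(A)] The matrix $B$ is acyclic. Let $\cB=\cI_B$, which is the module category of a finite-dimensional hereditary algebra, and let $\mathcal D=D^b(\cB)$.
\item[(S)] The matrix $B$ is skew-symmetric. Take all $d_i=1$ and $\kappa=\CC$, and choose a nondegenerate potential on the quiver of $B$~\cite{DWZ}.
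Let $\cB\subseteq\cI_B$ be the category of finite-dimensional modules over the completed Jacobian algebra, and let $\mathcal D$ be the finite-dimensional derived category of the Ginzburg dg algebra.
\end{enumerate}
In both cases $\cB$ is the heart of a bounded t-structure on $\mathcal D$.
We use the standard categorification of $c$-vectors, in the following form.
For case~(A) see~\cite{ST,IOTW} together with~\cite{BY}, and for case~(S) see~\cite{Nag} and~\cite[Section~7]{Kel}.

\begin{theorem}\label{thm:known}
Each seed $t$ has an associated torsion pair $(T_t,F_t)$ in $\cB$, with $T_t=0$ at the initial seed, such that the following hold.
\begin{enumerate}
\item[(a)] Let $\cH_t\subset\mathcal D$ be the tilted heart, consisting of the objects with $H^0\in F_t$, $H^1\in T_t$ and no other cohomology.
Then $\cH_t$ is a length category with $n$ simple objects, whose classes are the $c$-vectors of $t$.
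\item[(b)] Let $t\to t'$ be an edge with positive $c$-vector $c$, and let $E$ be the simple object of $\cH_t$ of class $c$.
Then $T_t\subset T_{t'}$ and $T_{t'}\cap F_t=\add E$.
\end{enumerate}
\end{theorem}

By~(a), the class $T_t$ determines $t$.

\begin{lemma}\label{lem:neighbors}
A torsion class of $\cB$ which strictly contains $T_t$ contains $T_{t'}$ for some edge $t\to t'$.
A torsion class strictly contained in $T_t$ is contained in $T_{t'}$ for some edge $t'\to t$.
\end{lemma}

\begin{proof}
Let $U\supsetneq T_t$, and choose $0\neq N\in U\cap F_t$. Let $E$ be a simple quotient of $N$ in $\cH_t$.
Since $F_t$ is a torsion class of $\cH_t$, we have $E\in F_t$.
The cokernel of $N\to E$ in $\cB$ is $H^1$ of its kernel in $\cH_t$, so it lies in $T_t$.
Hence $E\in U$, and $U$ contains the corresponding class $T_{t'}$. The second statement is dual.
\end{proof}

\begin{lemma}\label{lem:pi}
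We have $\cE\subseteq\cB$, and $\pi(U)=U\cap\cE$ is a surjective lattice homomorphism from the torsion classes of $\cB$ to $\Camb(B)$.
\end{lemma}

\begin{proof}
The first claim needs proof only in case~(S).
An exceptional representation $M$ has a dense orbit in the space of all quiver representations of dimension $[M]$.
Nilpotence is a closed condition, so all of these representations are nilpotent. Thus the support of $M$ contains no oriented cycle.
Each path in a cyclic derivative of the potential visits all the vertices of some oriented cycle, so it acts on $M$ by zero.

The category $\cB$ is closed under submodules and quotients in $\cA$, so torsion pairs of $\cA$ restrict to torsion pairs of $\cB$.
Every torsion pair $(U,F)$ of $\cB$ arises in this way, from $T(U)$.
So $\pi$ is a well-defined surjection, and $\pi(U)^\perp=F\cap\cE$.
It therefore preserves meets and joins.
\end{proof}

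\subsection{The exchange graph}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cyclic}]
Put $x_t=\pi(T_t)$.

Let $\theta\in V^*$ vanish on no root, and let $T_\theta\subseteq\cA$ be the torsion class of modules all of whose nonzero quotients have $\theta<0$.
Then $T_\theta^\perp$ consists of the modules all of whose submodules have $\theta\geq0$.
By Theorem~\ref{thm:model}, the biclosed set of $T_\theta$ is $J_\theta$.
If $\theta\in\Cone(t)$, then $\theta$ is positive on every nonzero object of $\cH_t$, so $T_t\subseteq T_\theta$ and $F_t\subseteq T_\theta^\perp$.
Hence $T_\theta\cap\cB=T_t$ and $J_\theta\in x_t$.

Let $t\to t'$, $c$ and $E$ be as in Theorem~\ref{thm:known}(b). The gap of $[x_t,x_{t'}]$ is $\{E\}\cap\cE$.
The module $E$ is a brick, so it lies in $\cE$ if and only if $c\in\Phi$.
Thus $x_t=x_{t'}$ if $c\notin\Phi$. If $c\in\Phi$, then $x_t\lessdot x_{t'}$, with root label $c$ by Remark~\ref{rem:labels}.
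In particular, $t\mapsto x_t$ is not injective if some $c$-vector is not a real root.

Now assume that every $c$-vector is a real root. This is the case when $B$ is acyclic~\cite{ST}.
By Theorem~\ref{thm:structure}, each set in $x_t$ contains the root labels of the lower covers of $x_t$ and omits those of its upper covers.
So $J_\theta\in x_t$ implies $\theta\in\Cone(t)$.

Suppose that $\pi(U)=x_t$. Then $U\vee T_t$ and $U\wedge T_t$ also map to $x_t$.
No edge at $t$ is contracted, so Lemma~\ref{lem:neighbors} forces both to equal $T_t$. Hence $U=T_t$, and $t\mapsto x_t$ is injective.

Finally, let $x_t\lessdot y$ in $\Camb(B)$. Write $y=\pi(U)$; after joining with $T_t$ we may assume that $U\supsetneq T_t$.
By Lemma~\ref{lem:neighbors} there is an edge $t\to t'$ with $x_t<x_{t'}\leq y$, so $y=x_{t'}$.
Lower covers are handled dually.
Thus the edges of the Hasse diagram at $x_t$ are exactly the images of the edges at $t$.
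The image of the exchange graph is therefore a connected component, and it contains the minimum element $\pi(0)$.
\end{proof}

\begin{remark}
For acyclic $B$, the fibers of the Cambrian projection of Reading and Speyer are the sets of elements of $W$ whose chambers lie in a common $g$-vector cone~\cite{RS11,RS16}.
So, by Theorem~\ref{thm:main}, our congruence restricts to theirs on the finite biclosed sets.
Theorem~\ref{thm:main} also identifies the maximal green sequences of $B$ with the finite maximal chains of $\Camb(B)$.
\end{remark}

\begin{eg}
Let $B$ be the matrix of an oriented cycle with $n\geq3$ vertices.
Then $\cE$ consists of the uniserial representations of length less than $n$.
These are the indecomposable modules for the path algebra modulo paths of length $n-1$, so $\Camb(B)$ is the lattice of torsion classes of that algebra.
By~\cite{BD}, this is the affine Tamari lattice, whose Hasse diagram is the exchange graph of type $D_n$.
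\end{eg}

\subsection{Noncrossing partitions}

Let $B$ be acyclic, and let $\mathbf c\in W$ be the Coxeter element in which $s_i$ precedes $s_j$ whenever $b_{ij}>0$.
The \newword{noncrossing partitions} are the elements of the interval $[1,\mathbf c]$ in absolute order.
In finite type, Reading~\cite{Rea07} matched them with the elements of the Cambrian lattice by multiplying cover reflections.
The same rule now works in general.

\begin{corollary}
Let $x$ lie in the component of the minimum element in the Hasse diagram of $\Camb(B)$.
The root labels of the lower covers of $x$ can be listed as $\beta_1,\ldots,\beta_r$ with $\omega(\beta_p,\beta_q)\geq0$ for $p<q$.
The rule $x\mapsto s_{\beta_1}\cdots s_{\beta_r}$ is a well-defined bijection from this component to $[1,\mathbf c]$.
\end{corollary}

\begin{proof}
We combine Theorem~\ref{thm:main} with three known facts about the hereditary category $\cB$.
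First, the $T_t$ are all of the functorially finite torsion classes~\cite{Hub}.
Second, sending such a class to the wide subcategory whose simple objects label its lower covers is a bijection onto the wide subcategories generated by exceptional sequences~\cite{IT,Rin16,Asai}.
Third, multiplying the reflections of any generating exceptional sequence is a bijection from these subcategories to $[1,\mathbf c]$~\cite{HK}.

The simple objects of such a subcategory can be ordered into an exceptional sequence.
For two of them we have $\omega([X],[Y])=\ext^1_\cB(X,Y)-\ext^1_\cB(Y,X)$, and at most one term is nonzero.
So the orderings in the statement are exactly the exceptional ones.
\end{proof}

\end{document}
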